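# The conjugacy class of a random matrix is universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ matrix with independent non-degenerate entries over a fixed finite field or finite commutative ring. We prove that the entire conjugacy class of $A$ is exponentially close, in total variation, to that of a uniform matrix. Thus the theory of conjugation-invariant statistics of uniform matrices applies, for example, to random $0/1$ matrices modulo any fixed integer. We obtain a prime number theorem for their characteristic polynomials and confirm conjectures of Luh, Meehan and Nguyen. We also prove that, for any fixed non-constant law on $\mathbb Z$, the characteristic polynomial of an i.i.d. matrix has Galois group $S_n$ with probability tending to one.

## 1. Introduction

### Previous results

Fulman and Guralnick [FG] bound the probability that a uniform element of a finite classical group has a given characteristic polynomial. They use this to show that almost no element lies in a proper irreducible subgroup, apart from the obvious exceptions. This extends theorems of Łuczak–Pyber [ŁP] and Shalev [Sha]. Like most of the theory of random matrices over finite fields [St, HS, F], their work rests on exact formulas for the uniform measure. We ask whether this theory survives for other distributions, such as $0/1$ matrices.

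It was known to survive for *local* statistics.

- Maples [M] and Wood [W] proved universality of the cokernel. Lvov [L] obtained exponential rates over finite local rings.
- Luh, Meehan and Nguyen [LMN] treated divisibility of the characteristic polynomial by fixed irreducible polynomials.
- Cheong and Yu [CY] treated the cokernel of a fixed polynomial in the matrix.
- Shen [She] treated any fixed finite set of primary components of the rational canonical form, even for sparse matrices.

These results do not see the large irreducible factors, which make up almost all of the characteristic polynomial. The methods also face an obstacle. They need one column to equidistribute in a module of size $q^d$, and a $0/1$ column cannot do so once $q^d>2^n$.

Luh, Meehan and Nguyen [LMN, §11] conjectured that the laws of Stong and Hansen–Schmutz for the degrees of all the irreducible factors are universal. They also conjectured that, for models such as $0/1$ and $\pm1$ matrices, the statistics modulo different primes are asymptotically independent.

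### New results

Let $R\ne0$ be a finite commutative ring and let $0<\alpha<1$. A law $\mu$ on $R$ is **$\alpha$-balanced** if, for independent $a,a'\sim\mu$ and every proper additive subgroup $H<R$,
$$\mathbb P(a-a'\in R^\times\setminus H)\ge\alpha .$$
Over a field, this follows from the usual condition that each coset of a proper additive subgroup has probability at most $1-\alpha$. Over $\mathbb Z/Q\mathbb Z$, it just says that $a-a'$ is a unit with probability at least $\alpha$.

Write $[A]$ for the $\mathrm{GL}_n(R)$-conjugacy class of $A$, and $\varphi_A$ for its characteristic polynomial. Let $U$ be uniform in $M_n(R)$, and let $U_\tau$ be uniform among the matrices of trace $\tau$.

**Theorem 1.** *There are $c,C>0$, depending only on $R$ and $\alpha$, such that if $A\in M_n(R)$ has independent $\alpha$-balanced entries, then*
$$d_{\rm TV}([A],[U])\le Ce^{-cn}.$$
*If instead the diagonal is deterministic with sum $\tau$, and the other entries are independent and $\alpha$-balanced, then $d_{\rm TV}([A],[U_\tau])\le Ce^{-cn}$.*

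The entries need not be identically distributed. The rate is optimal up to the value of $c$: the trace of a fair $0/1$ matrix modulo $3$ has a nontrivial Fourier coefficient of modulus $2^{-n}$.

**Corollary 2.** *Fix $q$ and $\alpha$, and let $A\in M_n(\mathbb F_q)$ have independent $\alpha$-balanced entries.*

*(a)* $\displaystyle \mathbb P(\varphi_A\text{ is irreducible})=\frac1n\prod_{i\ge1}(1-q^{-i})+O(e^{-cn}).$

*(b) Conditioned on invertibility, $[A]$ is within $O(e^{-cn})$ of the class of a uniform element of $\mathrm{GL}_n(q)$. In particular, the same holds for the full list of degrees of the irreducible factors of $\varphi_A$.*

*(c) Conditioned on invertibility, with probability $1-o(1)$ every irreducible subgroup containing $A$ contains $\mathrm{SL}_n(q)$. Two independent such matrices generate a group containing $\mathrm{SL}_n(q)$ with probability $1-o(1)$.*

**Corollary 3.** *Let $A\in M_n(\mathbb Z)$ have i.i.d. entries with a fixed law that has two distinct atoms $a,a'$.*

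*(a) For fixed distinct primes $q_1,\dots,q_k$ not dividing $a-a'$, the classes $[A\bmod q_j]$ are jointly within $O(e^{-cn})$ of the classes of independent uniform matrices.*

*(b) With probability $1-o(1)$, $\varphi_A$ is irreducible over $\mathbb Q$ and has Galois group $S_n$.*

Corollary 2(b) proves the first conjecture of [LMN] quoted above. Corollary 3(a) proves the second for the $0/1$ and $\pm1$ models, and for every fixed law outside a finite set of primes.

Irreducibility in Corollary 3(b) was conjectured by Babai and by Vu and Wood. Eberhard [E] proved irreducibility and $\mathrm{Gal}\ge A_n$ for finitely supported laws, assuming either the extended Riemann hypothesis or uniformity modulo a product of four primes. He left open the choice between $A_n$ and $S_n$. The recent zero-free half-plane of Cureton and Thorner (see [CGHN, §3.1]) should be able to replace the Riemann hypothesis in his argument. What is new here is the full group $S_n$ and the absence of any condition on the law. Our proof uses no zeta functions. For polynomials with independent coefficients, the full symmetric group has recently been obtained for certain laws of large entropy [BBK].

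We do not treat symmetric matrices, or rings that grow with $n$.

### Idea of the proof

Border an $m\times m$ matrix by $r$ extra rows and $s$ extra columns, and change basis by a uniformly random $g$. Let $\Delta_m(r,s)$ be the entropy deficit of the result.

A further column becomes a random combination $\sum_i y_i\,ge_i$. Hypercontractivity shows that its deficit is smaller, by a constant factor, than that of a single basis vector $ge_i$, up to terms that telescope. On the other hand, revealing a basis vector and its dual turns the object into one of size $m-1$ with a wider border. These two facts force a weighted sum of the deficits to decrease with $m$.

This controls only differences of the $\Delta_m(r,s)$. The missing boundary condition is essentially the case of a matrix with one uniform row, which we treat first, in Sections 3 and 4.

## 2. Preliminaries

In Sections 2–6, the constants $c,C>0$ and all implied constants depend only on $R$ and $\alpha$, and $m$ is large. Characters are additive. Norms and Fourier coefficients refer to the uniform probability measure unless another measure is shown.

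A random $a\in R$ is **$\theta$-spread** if $|\mathbb E\chi(a)|\le\theta$ for every nontrivial character $\chi$. This property passes to quotient rings. By Fourier inversion, a $\theta$-spread variable lies in a given coset of a proper subgroup with probability at most $\theta_1=(1+\theta)/2$.

**Lemma 2.1.** *Put $\gamma=\alpha/2$. There is $\theta\in(0,1)$ such that every $\alpha$-balanced $\mu$ can be written as $\gamma\nu+(1-\gamma)\mu'$, where:*

- *$\mu$, $\nu$ and $\mu'$ are $\theta$-spread;*
- *there is a pair $(a,a')$, with both marginals $\nu$, whose difference is always a unit.*

*Proof.* If $\chi$ is nontrivial, then $|\hat\mu(\chi)|^2\le1-\alpha(1-\cos(2\pi/|R|))$.

Let $(a,a')$ be two independent samples of $\mu$, conditioned to have unit difference, and let $\nu$ be their common marginal. Then $\nu\le\mu/\alpha$. So $\mu'\ge\mu/2$, and $\mu'$ is $(\alpha/4)$-balanced. With probability at least $\alpha$ we have $\chi(a)\ne\chi(a')$, and then $|\chi(a)+\chi(a')|/2\le\cos(\pi/|R|)$. This bounds $|\hat\nu(\chi)|$ away from $1$. ∎

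Fix this $\theta$ and put $\rho=\sqrt\theta$. The *weight* of a vector is its number of nonzero coordinates. The weight $\mathrm{wt}(\chi)$ of a character of $R^m$ is the number of coordinates on which it is nontrivial.

The hypercontractivity theorem for finite product spaces [O, Chapter 10] gives an exponent $p\in(1,2)$, depending only on $\rho$ and $|R|$, such that
$$\sum_\chi\rho^{\mathrm{wt}(\chi)}|\hat f(\chi)|^2\le\|f\|_p^2\qquad\text{for all }m\text{ and all }f:R^m\to\mathbb R. \tag{1}$$
Fix this $p$. By pulling functions back, (1) also holds over quotient rings of $R$.

For a probability measure $P$ and a nonnegative measure $Q$, not necessarily normalized, put $D(P\|Q)=\sum P\log(P/Q)$. We use the standard passage from norm inequalities to entropy inequalities (see [CC]).

**Lemma 2.2.** *Let $P$ be a law on a product of two finite sets, with marginals $P_1,P_2$. Let $P\ll Q$ and $P_i\ll Q_i$. Suppose that for some $u\ge1$ and all $f,h\ge0$,*
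$$\int f(x_1)h(x_2)\,dQ\le\Lambda\,\|f\|_{L^u(Q_1)}\|h\|_{L^u(Q_2)}.$$
*Then $D(P_1\|Q_1)+D(P_2\|Q_2)\le uD(P\|Q)+u\log\Lambda$.*

*Proof.* Take $f=(P_1/Q_1)^{1/u}$ and $h=(P_2/Q_2)^{1/u}$, which have norm one. Jensen's inequality gives $\mathbb E_P\log(fhQ/P)\le\log\Lambda$. ∎

## 3. Matrices with one free row

For $B\in M_m(R)$ and a column $y\in R^m$, define the $R[t]$-module
$$N(B,y)=R^m/R[B]y\;\cong\;R[t]^m\big/\langle (t-B)e_1,\dots,(t-B)e_m,\;y\rangle ,$$
where $t$ acts on $R^m$ as $B$. Let $\mathcal A(B,y)$ be the set of $(m+1)\times(m+1)$ matrices whose first $m$ rows are $(B\ \ y)$.

Call $(B,y)$ and $(B',y')$ *equivalent* if $B'=g(B+yx)g^{-1}$ and $y'=gy$ for some $g\in\mathrm{GL}_m(R)$ and some row $x$. This is an equivalence relation, and it preserves $N$. For equivalent pairs,
$$\begin{pmatrix}g&0\\-x&1\end{pmatrix}\ \text{ fixes }e_{m+1}\text{ and conjugates }\mathcal A(B,y)\text{ onto }\mathcal A(B',y'). \tag{2}$$
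Over a field, the next lemma is the single-input case of the Kronecker–Brunovský classification in control theory.

**Lemma 3.1.** *Pairs of the same size with $N(B,y)\cong N(B',y')$ are equivalent.*

*Proof.* Since $R$ is a product of local rings, we may assume that it is local, with maximal ideal $\mathfrak m$. We induct on $m$, the case $m=0$ being trivial. We have $y\notin\mathfrak mR^m$ exactly when $\dim N/\mathfrak mN<m$. So $y$ and $y'$ both lie outside $\mathfrak mR^m$, or both lie inside it.

In the first case, conjugate so that $y=y'=e_m$. Let $(B_1\ \ y_1)$ be the first $m-1$ rows of $B$. Then $N(B,e_m)\cong N(B_1,y_1)$, and similarly for $B'$. By induction and (2), a conjugation fixing $e_m$ makes the first $m-1$ rows of $B$ and $B'$ equal. Then $B'-B=e_mx$ for some $x$, as required.

In the second case, both surjections $R^m\to N$ are isomorphisms modulo $\mathfrak m$. Lifting one through the other gives an automorphism of $R^m$. After conjugating by it, we may assume that
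$$R[B]y=R[B']y'=:L\subseteq\mathfrak mR^m,\qquad B'-B\in\mathrm{Hom}(R^m,L).$$
Consider the submodule of $\mathrm{Hom}(R^m,L)$ consisting of all $hB-B'h+y'x$, with $h\in\mathrm{Hom}(R^m,L)$ and $x$ a row. Taking $h=B'^ky'x$ and inducting on $k$, we see that it contains every $B'^ky'x$. So it is all of $\mathrm{Hom}(R^m,L)$.

Write $B'-B=hB-B'h+y'x$. The matrix $g=1+h$ is invertible, it preserves $L$, and
$$B'':=gBg^{-1}=B'-y'xg^{-1}.$$
Our two pairs are therefore equivalent to $(B'',gy)$ and $(B'',y')$. Both $gy$ and $y'$ generate $L$ over the finite commutative ring $R[B'']$. Units lift from quotients of a finite ring, so the two generators differ by a unit of $R[B'']$. Conjugating by this unit finishes the proof. ∎

By Lemma 3.1 and (2), **for fixed $m$, the class of a uniform element of $\mathcal A(B,y)$ of trace $\tau$ has a law $\kappa(N,\tau)$ that depends only on $\tau$ and the isomorphism class of $N=N(B,y)$.**

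## 4. Universality of the module $N$

Call a random pair $(B,y)$ *admissible* if its entries are independent and all of them, except possibly the diagonal entries of $B$, are $\theta$-spread. The uniform pair is admissible.

**Proposition 4.1.** *For any two admissible pairs of size $m$, the isomorphism classes of their modules $N$ are within $O(e^{-cm})$ in total variation.*

We first work over a residue field $K$ of $R$. Let $q=|K|$, and let $\psi$ be a nontrivial character of $K$. Let $(B,y)$ be admissible over $K$.

Following Wood [W], we separate codes from other matrices. For a constant $\delta$ chosen below, call a matrix $F\in K^{d\times m}$ of rank $d$ a *code* if every nonzero vector in its row space has weight at least $\delta m$.

**Lemma 4.2.** *There are $\delta,\varepsilon>0$ with $|R|^\varepsilon\theta^\delta<1$ such that, for $1\le d\le\varepsilon m$,*
$$q^d\sum_{F}\ \prod_{i=1}^m\max_v\mathbb P(FBe_i=v)=O(e^{-cm}),$$
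*where $F$ runs over the $d\times m$ matrices of rank $d$ that are not codes.*

*Proof.* Let $f_1,\dots,f_m$ be the columns of $F$. For $S\subseteq[m]$ and a row $u\in K^d$, put
$$\mathrm{wt}_S(u)=\#\{j\in S:uf_j\ne0\},\qquad W_S=\sum_u\theta^{\mathrm{wt}_S(u)}\in[1,q^d].$$
Fourier inversion gives, for every $S$,
$$\max_v\mathbb P(FBe_i=v)\le q^{-d}W_{[m]\setminus\{i\}}\le q^{-d}\,\theta^{-1[i\in S]}\,W_S. \tag{3}$$

Fix a small $\eta>0$. Choose $u_0\ne0$ such that $u_0F$ has weight less than $\delta m$. Start with the set $S$ consisting of the support of $u_0F$ and the indices of $d$ independent columns. As long as some $j$ satisfies $W_{S\cup\{j\}}<(1-\eta)W_S$, add it to $S$. There are at most $\eta^{-1}d\ln q$ additions. So $|S|\le2\delta m$ at the end, provided that $\varepsilon$ is small in terms of $\eta$ and $\delta$.

Every $f_j$ with $j\notin S$ now belongs to
$$T=\Big\{f\in K^d:\ u_0f=0,\quad (1-\theta)\sum_{u:\,uf\ne0}\theta^{\mathrm{wt}_S(u)}\le\eta W_S\Big\}.$$
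This set depends only on $S$, $u_0$ and $(f_j)_{j\in S}$. Its density $\sigma$ satisfies $0<\sigma\le1/2$.

Put $\eta'=2\eta/(1-\theta)$. Each $f\in T$ satisfies
$$\operatorname{Re}\sum_u\theta^{\mathrm{wt}_S(u)}\psi(uf)\ge(1-\eta')W_S.$$
Average over $T$ and apply Cauchy–Schwarz. With $h=1_T/\sigma$ and $\vartheta=2-2/p<1$, we get
$$(1-\eta')^2W_S\le\sum_u\theta^{\mathrm{wt}_S(u)}|\hat h(u)|^2\le\|h\|_p^2=\sigma^{-\vartheta}.$$
The second inequality is (1), applied to the pullback of $h$ under the surjection $K^S\to K^d$ given by the columns in $S$.

Given $S$, $u_0$ and $(f_j)_{j\in S}$, there are at most $(\sigma q^d)^{m-|S|}$ matrices $F$. By (3), they contribute at most
$$q^{-d|S|}\,\theta^{-|S|}\,(1-\eta')^{-2m}\,\sigma^{(1-\vartheta)m-|S|}$$
to the sum. There are at most $q^{d|S|}$ choices of $(f_j)_{j\in S}$ and $q^d$ choices of $u_0$. So, if $2\delta<1-\vartheta$, the quantity in the lemma is at most
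$$|R|^{2\varepsilon m}\,\theta^{-2\delta m}\,(1-\eta')^{-2m}\,2^{-(1-\vartheta-2\delta)m}\sum_{j\le2\delta m}\binom mj .$$
This is exponentially small if we choose $\eta$ and $\delta$ small, and then $\varepsilon$ smaller still. ∎

Fix these $\delta$ and $\varepsilon$ for the rest of the section.

**Lemma 4.3.** *Over $K$, the following hold.*

*(a) With probability $1-O(e^{-cm})$, no space $V$ of row vectors with $\dim V\le\varepsilon m$ and $VB\subseteq V+Ke_i^T$ for some $i$ contains a nonzero vector of weight less than $\delta m$.*

*(b) If $g$ is monic of degree at most $\varepsilon m/4$, then $\mathbb P(\dim\ker g(B)>\varepsilon m/2)=O(e^{-cm})$.*

*(c) For integers $1\le k\le\varepsilon m/2$, we have $\mathbb P(\dim N(B,y)\ge k)=O(m^2e^{-ck})$.*

*Proof.* (a) A space $V$ of dimension $d$ has $|\mathrm{GL}_d(K)|\ge q^{d^2}/4$ basis matrices $F$. If $V$ violates (a), none of these is a code, and each satisfies $FB=TF+ve_i^T$ for some $T\in M_d(K)$, $v\in K^d$ and $i$. There are $mq^{d^2+d}$ such triples. Lemma 4.2, summed over $d$, bounds the expected number of these $V$ by $O(e^{-cm})$.

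For (b) and (c), let $F$ be a code with $d\le\varepsilon m$, and let $a$ be any column of $(B\ \ y)$. Then $\mathbb P(Fa=v)\le q^{-d}(1+q^d\theta^{\delta m-1})$. Hence, for each $T\in M_d(K)$,
$$\mathbb E\,\#\{\text{codes }F:FB=TF\}\le2,\qquad \mathbb E\,\#\{\text{codes }F:FB=TF,\ Fy=0\}\le2q^{-d}. \tag{4}$$

(b) The composition factors of the left kernel of $g(B)$ have dimension at most $\deg g$. So, if this kernel has dimension greater than $\varepsilon m/2$, it contains an invariant subspace of some dimension $d\in(\varepsilon m/2,\varepsilon m]$. By (a) and (4), this has probability at most
$$O(e^{-cm})+\sum_{\varepsilon m/2<d\le\varepsilon m}8q^{-d^2}\#\{T\in M_d(K):g(T)=0\}.$$
For uniform $T$, the vectors $e_1,Te_1,\dots,T^ke_1$ are dependent with probability at most $\sum_{j=1}^kq^{j-d}\le2q^{k-d}$. Taking $k=\deg g$ proves (b).

(c) The dual of $N(B,y)$ is the invariant space $L=\{v:vB^jy=0\text{ for all }j\ge0\}$. Suppose that $\dim L\ge k$. If all composition factors of $L$ have dimension at most $k$, then $L$ has an invariant subspace of dimension $d\in[k,2k)$. By (a) and (4), this has probability $O(e^{-cm}+q^{-k})$.

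Otherwise $B$ has a left eigenvector $v$ over $\overline K$ with $vy=0$, whose eigenvalue has degree greater than $k$ over $K$. Call eigenvalues of such degree *large*. We show that this is unlikely.

Let $B_j$ be the leading $j\times j$ block of $B$. For $j<m$, let $x_j$ and $y_j$ be the row and column bordering it in $B_{j+1}$, and put $y_m=y$. For each large eigenvalue $\lambda$ of $B_j$, choose left and right eigenvectors $v$ and $u$, depending only on $B_j$.

The $K$-span of the coordinates of $v$ is nonzero and closed under multiplication by $\lambda$. So at least $k$ coordinates are linearly independent over $K$, and $\mathbb P(vy_j=0\mid B_j)\le\theta_1^k$. The same holds for $x_ju$. Outside an event of probability $2m^2\theta_1^k$, all these products are nonzero.

Assume this, and fix $\lambda$ of degree greater than $k$. The nullity of $\lambda-B_j$ increases by at most one at each step. Whenever it is positive, $y_j$ is outside the column space and $x_j$ is outside the row space, so the nullity decreases by one. Hence it never exceeds one. The left eigenvector of $B$ for any large eigenvalue is therefore unique up to scalars, and it satisfies $vy\ne0$. ∎

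We return to the ring $R$. The next step is a Lindeberg replacement of columns; compare [L].

**Lemma 4.4.** *Let $g\in R[t]$ be monic of degree at most $\varepsilon m/4$. For any two admissible pairs, the isomorphism classes of $N/gN$ are within $O(e^{-cm})$ in total variation.*

*Proof.* It suffices to change the law of one column $a$ of $(B\ \ y)$. Let $M$ be the quotient of $(R[t]/(g))^m$ by the relations coming from the other $m$ columns. Let $F:R^m\to M$ be the natural map, with image $G$. Then $M$ is independent of $a$, and $N/gN$ is determined by $M$ and $Fa$.

Assume that the conclusion of Lemma 4.3(a), and the bound $\dim\ker g(B)\le\varepsilon m/2$, hold over every residue field. This has probability $1-O(e^{-cm})$. We claim:

(i) $|M|\le|R|^{\varepsilon m}$.

(ii) Every nontrivial character $\chi$ of $G$ has $\mathrm{wt}(\chi\circ F)\ge\delta m$.

For each maximal ideal $\mathfrak m$, imposing one more relation turns $M/\mathfrak mM$ into a quotient of $\operatorname{coker}g(B\bmod\mathfrak m)$. So $\dim M/\mathfrak mM\le\deg g+\varepsilon m/2$, and Nakayama's lemma gives (i).

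Suppose that $\chi$ violates (ii), and extend it to $M$. Replace $\chi$ by $\chi(r\,\cdot)$ for a suitable $r\in R$, so that it is nontrivial on $M$ but trivial on $\mathfrak mM$ for some maximal ideal $\mathfrak m$. This does not increase $\mathrm{wt}(\chi\circ F)$. Now $\chi=\psi\circ\ell$ for a nonzero linear form $\ell:M/\mathfrak mM\to K=R/\mathfrak m$.

Define rows $v_k=(\ell(t^ke_j))_{j\le m}$ for $k\ge0$. They span a nonzero space $V$ of dimension at most $\deg g$. The relations of $M$ give $v_{k+1}-v_kB\in Ke_i^T$, where $i$ is the index of the column $a$ (any index if $a=y$). The first nonzero $v_k$ is either $v_0$ or a multiple of $e_i^T$, so it has weight less than $\delta m$. This contradicts Lemma 4.3(a) and proves (ii).

Properties (i) and (ii) depend only on the other columns. When they hold, Fourier inversion shows that $Fa$ is within $|R|^{\varepsilon m}\theta^{\delta m-1}$ of uniform on $G$, for either law of $a$. ∎

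*Proof of Proposition 4.1.* Let $\operatorname{supp}N$ be the set of maximal ideals $\mathfrak p$ of $R[t]$ with $N\ne\mathfrak pN$. Each has the form $(\mathfrak m,\pi)$, where $\pi$ is an irreducible factor of $\varphi_B\bmod\mathfrak m$. There are finitely many irreducible polynomials of each degree, so $|\operatorname{supp}N|=o(m)$ uniformly.

Call $N$ *$k$-small* if $\dim N/\mathfrak mN\le k$ for all $\mathfrak m$. By Lemma 4.3(c), for $k\le\varepsilon m/2$ this fails with probability $O(m^2e^{-c_0k})$, where $c_0>0$ is fixed. A $k$-small module has $k$ generators over $R$. By Cayley–Hamilton, it is killed by a monic polynomial of degree $k$.

Call a set $\mathcal P$ of maximal ideals *$l$-small* if $\sum_{\pi:(\mathfrak m,\pi)\in\mathcal P}\deg\pi\le l$ for each $\mathfrak m$. An $l$-small module has $l$-small support. There are at most $|R|^{l+1}$ such sets. For each of them, some monic $h$ of degree $l$ lies in all its members.

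Take $k=\lfloor\varepsilon_1m\rfloor$ and $l=\lfloor\varepsilon_2m\rfloor$, with $2k+l\le\varepsilon m/4$. Let $\mathcal C$ be any set of isomorphism classes. Partition those members of $\mathcal C$ that are killed by a monic polynomial of degree $k$ into sets $\mathcal C_g$, where $g$ runs over these polynomials and kills every member of $\mathcal C_g$. Then
$$\mathbb P(N\in\mathcal C)=\sum_g\mathbb P(N\in\mathcal C_g)+O(m^2e^{-c_0k}).$$

Let $\mathcal P$ run over the finite sets of maximal ideals not containing $g$. Then
$$1[N\in\mathcal C_g]=1[N/g^2N\in\mathcal C_g]\sum_{\mathcal P}(-1)^{|\mathcal P|}\,1[\mathcal P\subseteq\operatorname{supp}N].$$
Indeed, the sum is the indicator that $g$ acts nilpotently on $N$, and in that case $gN=g^2N$ forces $gN=0$.

Restricting the sum to $l$-small sets changes it only when $N$ is not $l$-small, and then by at most $2^{o(m)}$. Each remaining term is a function of $N/g^2hN$ for a monic $h$ of degree $l$. By Lemma 4.4, its expectations in the two models differ by $O(e^{-c_1m})$, where $c_1>0$ is fixed. So the two values of $\mathbb P(N\in\mathcal C)$ differ by
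$$O\Big(m^2e^{-c_0k}+|R|^ke^{o(m)-c_0l}+|R|^{k+l}e^{-c_1m}\Big).$$
Choose $\varepsilon_2$ small, and then $\varepsilon_1$ much smaller. ∎

## 5. Three entropy inequalities

It suffices to prove the second assertion of Theorem 1. The first follows by conditioning on the diagonal, since the trace is within $|R|\theta^n$ of uniform. So let the diagonal be deterministic. In this section and the next, logarithms are to base $|R|$.

### Setup

Conjugate $A$ by a uniformly random permutation matrix. Extend it to an infinite array $(a_{ij})$ by independent entries with one fixed $\alpha$-balanced law. *Mark* each off-diagonal position independently with probability $\gamma$. By Lemma 2.1, we may draw each entry from its law $\nu$ if the position is marked, and from its law $\mu'$ otherwise.

The *environment* $\omega$ consists of the permutation and the marks. **Throughout this section $\omega$ is fixed.** So the diagonal is deterministic, and the other entries are independent and $\theta$-spread. We write $x\lesssim y$ for $x\le y+O(e^{-cm})$. All estimates are uniform in $\omega$.

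For $m\le n$ and $r,s\ge0$, let $Z=Z_{m,r,s}=(A_m,X,Y)$, where:

- $A_m$ is the leading $m\times m$ block;
- $X$ is the $r\times m$ block directly below it;
- $Y$ is the $m\times s$ block directly to its right.

Let $g\in\mathrm{GL}_m(R)$ be uniform and independent of the array. Put
$$\tilde Z=(\tilde A,\tilde X,\tilde Y)=(gA_mg^{-1},\,Xg^{-1},\,gY),\qquad \Delta_m(r,s)=m^2-1+m(r+s)-H(\tilde Z).$$
This is the divergence of $\tilde Z$ from the uniform law on triples with the same trace. In particular, $\Delta_m(0,0)$ is the divergence of $[A_m]$ from the class of a uniform matrix with the same trace.

Write $\partial_r$ and $\partial_s$ for forward differences. If $y$ is the next column after $Y$, then $\partial_s\Delta_m=m-H(gy\mid\tilde Z)\in[0,m]$. Similarly $\partial_r\Delta_m\in[0,m]$.

For an index $i\in[m]$, put
$$b=ge_i,\qquad b^*=e_i^Tg^{-1},\qquad \xi=Xe_i=\tilde Xb,\qquad \zeta=e_i^TY=b^*\tilde Y,\qquad \mathcal E=(\tilde Z,\xi,\zeta).$$
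Define the following functions of $(r,s)$, which also depend on $m$ and $i$:
$$\beta=m-r-H(b\mid\mathcal E),\qquad \beta^*=m-s-H(b^*\mid\mathcal E),\qquad J=I(\xi,\zeta\,;\tilde Z).$$
Then $\beta$ is nondecreasing in $s$, $\beta^*$ is nondecreasing in $r$, and $J\ge0$ is nondecreasing in both. Also define
$$w(v)=|R|^r\,1[\tilde Xv=\xi],\qquad w^*(v^*)=|R|^s\,1[v^*\tilde Y=\zeta].$$
We identify these densities with the corresponding measures. Thus $\beta$ is the average divergence from $w$ of the law of $b$ given $\mathcal E$, and similarly for $\beta^*$.

Let $T\subseteq[m]$ contain each index independently with probability $\rho$. Call $T$ *bad* if the columns of $X$ outside $T$ do not generate $R^r$. A union bound over the nontrivial characters of $R^r$ gives $\mathbb P(T\text{ bad})\le|R|^r(\rho+(1-\rho)\theta_1)^m$. So there is $\varepsilon_0>0$ such that
$$|R|^{2(r+s)}\,\mathbb P(T\text{ bad})=O(e^{-cm})\qquad(r+s\le\varepsilon_0m). \tag{5}$$
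If $X$ is not surjective then every $T$ is bad, so the same bound holds for that event. It holds for $Y^T$ as well. When $X$ is surjective, $w$ is a probability measure. It follows that $\beta\gtrsim0$ and $\beta^*\gtrsim0$ in this range.

### A new column is more uniform than a basis vector

**Lemma 5.1.** *If $r+s\le\varepsilon_0m$ and the position $(i,m+s+1)$ is marked, then*
$$\partial_s\Delta_m\lesssim(p-1)\beta+2\,\partial_s(\beta+J).$$

*Proof.* Let $y$ be the next column, let $\tilde y=gy$, and let $\sigma$ be the law of $\tilde y$ given $\mathcal E$. We claim that for every unit $u$ and all $f,h\ge0$,
$$\mathbb E_{v\in R^m}\,\mathbb E_{z\sim\sigma}\ w(v)f(v)\,h(z+uv)\le\Lambda\,\|f\|_{L^p(w)}\|h\|_p, \tag{6}$$
where $\Lambda$ depends only on $\mathcal E$ and $\mathbb E\Lambda\lesssim1$.

Condition further on $(g,Z)$. It suffices to prove (6) with a constant depending on $(g,Z)$, and then take the conditional expectation of that constant given $\mathcal E$. After changing variables by $g$, the vector $z$ has the law of $y$, and $w(v)=|R|^r1[Xv=\xi]$.

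We have $|\mathbb E\chi(y)|\le\theta^{\mathrm{wt}(\chi)}$, and multiplication by $u$ preserves weights. So Fourier expansion and Cauchy–Schwarz bound the left side of (6) by
$$\Big(\sum_\chi\theta^{\mathrm{wt}(\chi)}|\hat h(\chi)|^2\Big)^{1/2}\Big(\sum_\chi\theta^{\mathrm{wt}(\chi)}|\widehat{fw}(\chi)|^2\Big)^{1/2}.$$
The first factor is at most $\|h\|_p$ by (1).

For the second, let $(fw)_T$ be the average of $fw$ over the coordinates outside $T$. The support of $\chi$ lies in $T$ with probability $\rho^{\mathrm{wt}(\chi)}$, and $\rho^2=\theta$. So (1) gives
$$\sum_\chi\theta^{\mathrm{wt}(\chi)}|\widehat{fw}(\chi)|^2=\mathbb E_T\sum_\chi\rho^{\mathrm{wt}(\chi)}|\widehat{(fw)_T}(\chi)|^2\le\mathbb E_T\|(fw)_T\|_p^2 .$$
If $T$ is not bad, then $w_T\equiv1$. Jensen's inequality then gives $((fw)_T)^p\le(f^pw)_T$, so $\|(fw)_T\|_p\le\|f\|_{L^p(w)}$. For every $T$ we have $\|(fw)_T\|_p\le|R|^r\|f\|_{L^p(w)}$. So the constant $1+|R|^{2r}\,\mathbb P(T\text{ bad}\mid X)$ works, and (5) proves the claim.

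Now let $a=y_i$, which has law $\nu$. Using fresh randomness, couple it with $a'$ as in Lemma 2.1, and put $u=a'-a$. The column $y'=y+ue_i$ has the same law as $y$ and is independent of $(g,Z)$. Moreover $gy'=\tilde y+ub$.

Condition on $(\mathcal E,a,a')$, and apply Lemma 2.2, with exponent $p$, to the law $P$ of $(b,gy')$. Take $Q_1=w$ and $Q_2$ uniform. Take $Q$ to be the image of $w\otimes\sigma$ under $(v,z)\mapsto(v,z+uv)$, where $\sigma$ is still conditioned on $\mathcal E$ alone. The averages of the three divergences are
$$\begin{aligned}
\mathbb E\,D(P_1\|Q_1)&=m-r-H(b\mid\mathcal E,a,a')=\beta,\\
\mathbb E\,D(P_2\|Q_2)&=m-H(gy'\mid\mathcal E,a,a')\ge\partial_s\Delta_m,\\
\mathbb E\,D(P\|Q)&=m-r+H(\tilde y\mid\mathcal E)-H(b,\tilde y\mid\mathcal E,a)=\beta(r,s+1)+I(a;\tilde y\mid\mathcal E).
\end{aligned}$$
The first line uses that $(a,a')$ is independent of $(g,Z)$. The third uses that $a'$ is independent of $(g,Z,y)$ given $a$.

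By the chain rule,
$$J(r,s+1)=I(\xi,\zeta,a\,;\tilde Z,\tilde y)\ge J(r,s)+I(a;\tilde y\mid\mathcal E).$$
Since $\mathbb E\log\Lambda\lesssim0$, we obtain $\beta+\partial_s\Delta_m\lesssim p(\beta+\partial_s\beta+\partial_sJ)$. Finally, $p<2$ and both increments on the right are nonnegative. ∎

### Revealing a basis vector lowers the dimension

**Lemma 5.2.** *For each fixed $\eta\in(0,1)$ there is $\varepsilon_\eta\in(0,\varepsilon_0]$ such that, for $i=m$ and $r+s\le\varepsilon_\eta m$,*
$$\beta+\beta^*+J\lesssim(1+\eta)\big(\Delta_{m-1}(r+1,s+1)-\Delta_m(r,s)\big).$$
*The constants in the error term may depend on $\eta$.*

*Proof.* The group $\mathrm{GL}_m(R)$ is transitive on the pairs $(v,v^*)$ with $v^*v=1$. The stabilizer of $(e_m,e_m^T)$ is $\mathrm{GL}_{m-1}(R)$. The number of pairs is $|R|^{2m-1}(1-O(2^{-m}))$.

Write $g=g_0\operatorname{diag}(g_1,1)$, where $g_0$ is determined by $(b,b^*)$ and $g_1$ is uniform and independent. The triple $Z_{m,r,s}$ consists of $Z_{m-1,r+1,s+1}$, the independent entries $(\xi,\zeta)$, and the constant $a_{mm}$. The matrix $\operatorname{diag}(g_1,1)$ acts only on the first of these. Therefore
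$$H(\tilde Z,b,b^*)=2m-1+H(\tilde Z_{m-1,r+1,s+1})+H(\xi,\zeta)+O(2^{-m}).$$
Since $(\xi,\zeta)$ is a function of $(\tilde Z,b,b^*)$, the left side also equals $H(\tilde Z)+H(\xi,\zeta)-J+H(b,b^*\mid\mathcal E)$. Put $\Gamma=\Delta_{m-1}(r+1,s+1)-\Delta_m(r,s)$. Comparing the two expressions gives
$$\Gamma-J=2m-2-r-s-H(b,b^*\mid\mathcal E)+O(2^{-m}). \tag{7}$$

Up to the error term, the right side of (7) is the average divergence of the law of $(b,b^*)$ given $\mathcal E$ from the measure $Q$ with density
$$w(v)\,w^*(v^*)\,\mathcal K(v,v^*),\qquad \mathcal K=|R|^2\,1[v^*v=1,\ v^*\tilde Av=a_{mm}].$$
We verify the hypothesis of Lemma 2.2 for this $Q$, with $Q_1=w$, $Q_2=w^*$ and exponent $1+\eta$.

The function $\mathcal K-1$ is a sum of $|R|^2-1$ terms. Each is a constant of modulus one times a bicharacter
$$\Psi(v,v^*)=\chi_0(v^*v)\,\chi_1(v^*\tilde Av),$$
where $\chi_0$ and $\chi_1$ are not both trivial. Let $\sigma_\Psi$ be the density of $\{v:\Psi(v,\cdot)\equiv1\}$. The form $\mathbb E\,f(v)h(v^*)\Psi(v,v^*)$ is bounded by $\|f\|_1\|h\|_1$. By Parseval it is also bounded by $\sigma_\Psi^{1/2}\|f\|_2\|h\|_2$. Riesz–Thorin interpolation therefore bounds it by $\sigma_\Psi^{\eta/2}\|f\|_{1+\eta}\|h\|_{1+\eta}$.

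The density $\sigma_\Psi$ is unchanged if we replace $\tilde A$ by $A_m$. If $\chi_1$ is trivial, then $\sigma_\Psi\le2^{-m}$. Otherwise, all but a fraction $2^{-m}$ of the vectors $v$ have a coordinate $j$ with $\chi_1(v_j)\ne1$. Fix such a $v$. For each $k\ne j$, given the rest of row $k$, the equation $\Psi(v,e_k^T)=1$ confines $a_{kj}$ to a coset of a proper subgroup. Hence
$$\mathbb E\,\sigma_\Psi\le2^{-m}+\theta_1^{m-1}.$$

Apply the interpolated bound to $fw$ and $hw^*$, using $w\le|R|^r$ and $w^*\le|R|^s$. Apply Hölder's inequality to the main term $(\mathbb Efw)(\mathbb Ehw^*)$. This verifies the hypothesis of Lemma 2.2 with
$$\Lambda=1+|R|^{r+s}\Big(1[X\text{ or }Y^T\text{ is not surjective}]+\sum_\Psi\sigma_\Psi^{\eta/2}\Big).$$
If $\varepsilon_\eta$ is small, then (5) and Jensen's inequality give $\mathbb E\Lambda\lesssim1$. Lemma 2.2 and (7) now give $\beta+\beta^*\lesssim(1+\eta)(\Gamma-J)$. Since $J\ge0$, the lemma follows. ∎

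### The boundary condition

**Lemma 5.3.** *For $m<n$, we have $\Delta_{m+1}(0,0)\lesssim\Delta_m(1,1)-\Delta_m(0,1)$.*

*Proof.* Write $\tilde Z_{m,1,1}=(\tilde A,\tilde x,\tilde y)$. Put $\tau=\operatorname{tr}A_{m+1}$, and let $N$ be the isomorphism class of $N(\tilde A,\tilde y)$. The matrix $A_{m+1}$ is conjugate to
$$\begin{pmatrix}\tilde A&\tilde y\\ \tilde x&a_{m+1,m+1}\end{pmatrix}.$$
By Section 3, if $\tilde x$ were uniform given $(\tilde A,\tilde y)$, the class of this matrix would have conditional law $\kappa(N,\tau)$.

Let $P$ be the law of $N$, and let $Q$ be the corresponding law for a uniform pair. The first $m$ rows of a uniform $(m+1)\times(m+1)$ matrix of trace $\tau$ are uniform. So its class has law $\sum_NQ(N)\kappa(N,\tau)$. Data processing and the chain rule give
$$\Delta_{m+1}(0,0)\le D(P\|Q)+\mathbb E\,D\big(\text{law of }[A_{m+1}]\text{ given }N\ \big\|\ \kappa(N,\tau)\big).$$
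By convexity, the last term does not decrease if we condition on $(\tilde A,\tilde y)$ instead of $N$. By data processing, it is then at most
$$m-H(\tilde x\mid\tilde A,\tilde y)=\Delta_m(1,1)-\Delta_m(0,1).$$

Every possible value of $N$ has $Q$-probability at least $|R|^{-m(m+1)}$. At any atom with $P>Q$, we have $P\ln(P/Q)\le(P-Q)(1+\ln(1/Q))$. So $D(P\|Q)=O(m^2)\,d_{\rm TV}(P,Q)$, which is $O(e^{-cm})$ by Proposition 4.1. ∎

## 6. Proof of Theorem 1

Since $p<2$, we can fix $\eta\in(0,1)$ with
$$\lambda:=\frac{(p-1+\eta)(1+\eta)}{(1-\eta)^2}<1 .$$
Then fix $z\in[1-\eta,1)$ with $4\gamma^{-1}(z^{-1}-1)\le\eta$.

**Averaging over the environment.** Let $r+s\le\varepsilon_\eta m$, and let $1_i$ indicate that $(i,m+s+1)$ is marked. By Lemma 5.1 and monotonicity, for every $i$ and $\omega$,
$$1_i\,\partial_s\Delta_m\lesssim(p-1)\,1_i\,\beta+2\,\partial_s(\beta+J).$$
We average over $i\in[m]$ and over $\omega$, using three facts.

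- The quantity $\partial_s\Delta_m\in[0,m]$ does not depend on $i$, and $\sum_i1_i\ge(1-\eta)\gamma m$ with probability $1-O(e^{-cm})$.
- The quantity $\beta(r,s)$ does not involve column $m+s+1$, so it is independent of $1_i$.
- Because of the random permutation, the $\omega$-averages of $\beta$, $\beta^*$ and $J$ do not depend on $i$.

From now on, $\Delta_m,\beta,\beta^*,J$ denote $\omega$-averages. We obtain the first inequality below, and the second follows by transposition:
$$\begin{aligned}(1-\eta)\,\partial_s\Delta_m&\lesssim(p-1)\beta+2\gamma^{-1}\partial_s(\beta+J),\\ (1-\eta)\,\partial_r\Delta_m&\lesssim(p-1)\beta^*+2\gamma^{-1}\partial_r(\beta^*+J).\end{aligned} \tag{8}$$
Lemmas 5.2 and 5.3 also hold for the averages.

**Averaging over the border.** Put
$$\langle f\rangle=(1-z)^2\sum_{r,s\ge0}z^{r+s}f(r,s),\qquad \Phi_m=\langle\Delta_m(r+1,s+1)\rangle,\qquad G_m=\Phi_m-\langle\Delta_m\rangle .$$
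All our functions are $O(m(m+r+s))$. So the range $r+s>\varepsilon_\eta m$ contributes $O(e^{-cm})$ to every such average.

If $f\gtrsim0$ in the range $r+s\le\varepsilon_\eta m$, shifting the index gives $\langle\partial_sf\rangle\lesssim(z^{-1}-1)\langle f\rangle$, and likewise for $\partial_r$. Add the two inequalities (8), use the choice of $z$, and apply Lemma 5.2:
$$(1-\eta)\langle\partial_r\Delta_m+\partial_s\Delta_m\rangle\lesssim(p-1+\eta)\langle\beta+\beta^*+J\rangle\lesssim(p-1+\eta)(1+\eta)\big(\Phi_{m-1}-\langle\Delta_m\rangle\big).$$
Also
$$G_m=\langle\partial_s\Delta_m(r,s)+\partial_r\Delta_m(r,s+1)\rangle\le z^{-1}\langle\partial_r\Delta_m+\partial_s\Delta_m\rangle.$$
Hence $G_m\lesssim\lambda(\Phi_{m-1}-\Phi_m+G_m)$. Since $\lambda<1$,
$$G_m\lesssim\frac{\lambda}{1-\lambda}\,(\Phi_{m-1}-\Phi_m). \tag{9}$$

**Closing the recursion.** We have
$$\Delta_m(r,s)=\Delta_m(0,0)+\sum_{j<r}\partial_r\Delta_m(j,0)+\sum_{j<s}\partial_s\Delta_m(r,j).$$
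All the increments are nonnegative, and each of $\langle\partial_r\Delta_m\rangle$ and $\langle\partial_s\Delta_m\rangle$ is at most $G_m$. Summing the geometric weights gives $\langle\Delta_m\rangle\le\Delta_m(0,0)+2(1-z)^{-2}G_m$. By Lemma 5.3,
$$\Delta_m(0,0)\lesssim\Delta_{m-1}(1,1)-\Delta_{m-1}(0,0)\le(1-z)^{-2}G_{m-1}.$$
So $\Phi_m\lesssim C(G_m+G_{m-1})$. Now (9), at $m$ and $m-1$, gives $\Phi_m\lesssim C'(\Phi_{m-2}-\Phi_m)$ for a constant $C'$. That is,
$$\Phi_m\le\frac{C'}{1+C'}\,\Phi_{m-2}+O(e^{-cm})$$
for all large $m\le n$. Iterate from about $n/2$, where $\Phi_m=O(n^2)$. This gives
$$\Delta_n(0,0)\le\Phi_n=O(e^{-cn}).$$
The law of $[A]$ is the average of its laws given $\omega$. By convexity, its divergence from $[U_\tau]$ is at most $\Delta_n(0,0)$. Pinsker's inequality completes the proof. ∎

## 7. Proofs of the corollaries

Put $c_n(q)=\prod_{i=1}^n(1-q^{-i})$, which is at least $\max(1/4,\,1-2/q)$. Let $f\in\mathbb F_q[t]$ be monic and squarefree of degree $n$, with irreducible factors of degrees $d_j$. The matrices with characteristic polynomial $f$ form one class, with centralizer $(\mathbb F_q[t]/(f))^\times$. So
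$$\mathbb P(\varphi_U=f)=c_n(q)\Big/\prod_j(q^{d_j}-1). \tag{10}$$

*Proof of Corollary 2.* There are $q^n/n+O(q^{n/2})$ monic irreducible polynomials of degree $n$. So (a) follows from (10) and Theorem 1. Invertibility is a property of the class and has probability at least $1/4$ for $U$, which gives (b).

Shalev [Sha] proved that, for fixed $q$, the proportion of elements of $\mathrm{GL}_n(q)$ lying in an irreducible subgroup not containing $\mathrm{SL}_n(q)$ tends to $0$ (see also [FG]). This property is invariant under conjugation, so (b) gives the first part of (c).

For the second part, it remains to exclude a common invariant subspace. The expected number of invariant subspaces of $U$ is
$$\sum_d\binom nd_q\,q^{-d(n-d)}\le4(n+1).$$
So, by Theorem 1, $A$ has at most $n^2$ invariant subspaces with probability $1-o(1)$. The matrices preserving a given proper nonzero subspace form a linear space of codimension at least $n-1$. The second matrix lies in it with probability at most $\theta_1^{n-1}$. Conditioning on invertibility changes these bounds by a constant factor, so a union bound finishes the proof. ∎

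*Proof of Corollary 3.* The law is balanced modulo $q_1\cdots q_k$, because $a-a'$ is a unit. So (a) follows from Theorem 1 and the Chinese remainder theorem.

For (b) we compare factorizations modulo several primes, as in [BK, E]. Fix $\epsilon>0$. Łuczak and Pyber [ŁP] proved that there is $k=k(\epsilon)$ such that, for large $n$, $k$ independent uniform permutations invariably generate $S_n$ with probability at least $1-\epsilon$. This means that every subgroup containing elements of all $k$ cycle types is $S_n$.

Over $\mathbb F_q$, call $f$ *good* if it is squarefree and $f(0)\ne0$. At least a fraction $1-2/q$ of the monic polynomials of degree $n$ are good. By (10), $\varphi_U$ is good with probability at least $1-4/q$.

There are at most $(q^d-1)/d$ monic irreducible polynomials of degree $d$ other than $t$. So, again by (10), the probability that $\varphi_U$ is good and has $n_d$ factors of degree $d$, for each $d$, is at most $\prod_d1/(n_d!\,d^{n_d})$. This is exactly the probability that a uniform permutation has that cycle type. Hence $U$ can be coupled with a uniform permutation so that, with probability at least $1-4/q$, $\varphi_U$ is good and its factorization type equals the cycle type.

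Choose distinct primes $q_1,\dots,q_k>4k/\epsilon$ not dividing $a-a'$. By (a), with probability at least $1-2\epsilon-o(1)$, the polynomials $\varphi_A\bmod q_j$ are all squarefree and their factorization types invariably generate $S_n$. By Dedekind's theorem, the Galois group of $\varphi_A$ contains elements of these cycle types. So it is $S_n$, and in particular $\varphi_A$ is irreducible. Since $\epsilon$ was arbitrary, (b) follows. ∎
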